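# Lower bounds of maximal order for the resonances of sign-changing potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V\neq0$ be any real, bounded, compactly supported potential on $\mathbb R^n$, $n\ge2$. We prove that, for all coupling constants $g$ outside a set of Hausdorff dimension zero, the resonance counting function of $-\Delta+gV$ has the maximal order of growth $n$. In even dimensions we obtain the optimal lower bound $cr^n$ on every non-physical sheet. In odd dimensions we lose at most a power of $\log r$. With no exceptional couplings, we prove the optimal bound for every radial potential in every dimension and for every even potential in even dimensions. We also show that Vodev's upper bound is sharp, over a wide range of angles, for every real potential in even dimensions.

## 1. Introduction

Throughout, $V\in L^\infty_c(\mathbb R^n;\mathbb R)$, $V\ne0$ and $n\ge2$. The cut-off resolvent of $-\Delta+V$, as a function of $\lambda$ with energy $\lambda^2$, continues meromorphically from $\operatorname{Im}\lambda>0$. It continues to $\mathbb C$ if $n$ is odd, and to the logarithmic cover of $\mathbb C\setminus\{0\}$ if $n$ is even. Its poles are the resonances.

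Let $N_m(r;V)$ count, with multiplicity, the resonances with $|\lambda|\le r$ and $m\pi<\arg\lambda<(m+1)\pi$. For even $n$ we take $m\in\mathbb Z\setminus\{0\}$. For odd $n$ we always take $m=1$ and write $N=N_1$. For even $n$, let $N(r,a;V)$ count the resonances with $|\lambda|\le r$ and $|\arg\lambda|\le a$.

Zworski [Z89a] and Vodev [Vo] proved that, for large $r$ and $a$,
$$N(r;V)\le Cr^n\quad(n\text{ odd}),\qquad N(r,a;V)\le Ca\big(r^n+(\log a)^n\big)\quad(n\text{ even}).\tag{1.1}$$
It is a long-standing open problem whether the exponent $n$ is attained by every nonzero real potential; see [Z17, Cu]. Reality is essential, since there are complex potentials without resonances [C06].

### Previous results

*General potentials.* In odd dimensions, Sá Barreto [SB01] proved $\limsup N(r;V)/r>0$ for smooth $V$. Smith and Zworski [SZ] proved that a bounded $V$ has at least one resonance, and infinitely many if $V\in H^{(n-3)/2}$. In even dimensions, Sá Barreto [SB99] and Chen [Ch] proved an almost logarithmic lower bound for $N(r,\log r;V)$, along a sequence of radii, for smooth $V$. Christiansen [C17] proved, with a quantitative bound, that bounded potentials have infinitely many resonances in even dimensions $n\ne4$.

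*Radial potentials.* Asymptotics of order $r^n$ are known for certain radial potentials that jump at the edge of their support ([Z89b] for odd $n$, [Cu] for even $n$; see also [CH10]).

*Potentials of one sign.* Suppose $\pm V$ dominates a positive multiple of the indicator of a ball. For odd $n$ one has $N(r;V)\ge cr^{n-1}$ [LP, Va], and $\limsup\log N(r;gV)/\log r=n$ for $g$ outside a polar set [C05]. For even $n$ one has $\limsup\log N_m(r;V)/\log r=n$ [C13].

*Generic potentials.* Maximal growth is Baire generic. It also holds off pluripolar sets in analytic families that contain a potential already known to have it [C05, CH05, CH10, DV, Cu]. These results do not apply to the multiples of an arbitrary sign-changing potential.

### New results

**Theorem 1.** *For every $V$ there are $c>0$ and a set $\mathcal Z\subset\mathbb R$ of Hausdorff dimension zero such that the following hold for $g\in\mathbb R\setminus\mathcal Z$ and $r\ge r_0(V,g,m)$.*

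*(a) If $n$ is even, then $N_m(r;gV)\ge cr^n$ for every $m\neq0$.*

*(b) If $n$ is odd, then $N(r;gV)\ge r^n/(\log r)^n$. In particular, $\log N(r;gV)/\log r\to n$.*

*(c) If $n$ is odd and $V$ either is even or has one sign, then $N(r;gV)\ge cr^n$.*

Here $V$ is called even if $V(-x)=V(x)$. The next two theorems have no exceptional couplings.

**Theorem 2.** *Suppose that (a) $V$ is radial, or (b) $n$ is even and $V$ is even. Then there is $c>0$ such that $N_m(r;V)\ge cr^n$ for every $m$ as above and all $r\ge r_0(V,m)$.*

**Theorem 3.** *Let $n$ be even. For every $V$ there are $c,C>0$ such that, for all large $r$, the bound $N_m(r;V)\ge cr^n$ holds for all but at most $Cr^{n-1}$ of the integers $0<|m|\le e^{cr}$. Consequently, after adjusting the constants,*
$$c\,a\,r^n\le N(r,a;V)\le C\,a\,r^n\qquad\text{for } Cr^{n-1}\le a\le e^{cr}.$$

These results do not settle the problem completely. We do not prove that $\mathcal Z=\{0\}$, and we do not remove the logarithm in Theorem 1(b).

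Our starting point is Drouot's work [D] on rapidly oscillating potentials in the plane, which follows [DVW]. There the mean of the potential is negligible. The pole is created by the second Born term, which has a sign even when $V$ does not. In Section 5 we show that at high imaginary frequency this term has many exponentially large eigenvalues, and that varying $g$ separates it from the indefinite first Born term. Section 4 uses instead the subharmonicity of Birman–Schwinger eigenvalues, and Section 6 uses unitarity. The reduction to a determinant in a half-plane, and the use of the imaginary axis and of complex couplings, follow [LP, C05, CH10, C13].

## 2. The scattering determinant

Fix a ball $B$ centred at $0$ and containing $\operatorname{supp}V$. Let $R_0(\lambda)$ be the continuation of $(-\Delta-\lambda^2)^{-1}$, compressed to $L^2(B)$. Define $E(\lambda):L^2(\mathbb S^{n-1})\to L^2(B)$ by
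$$E(\lambda)\varphi(x)=\int_{\mathbb S^{n-1}}e^{i\lambda x\cdot\omega}\varphi(\omega)\,d\omega .$$

We work in the union of $\{\operatorname{Im}\lambda\ge0,\ |\lambda|\ge2\}$ and the strip $\mathcal S=\{\operatorname{Re}\lambda\ge2,\ |\operatorname{Im}\lambda|\le1\}$. There $\|R_0(\lambda)\|\le C/|\lambda|$, so $\|gVR_0(\lambda)\|\le\frac12$ for complex $|g|\le c_0|\lambda|$. For such $g$, and with $\alpha=\pi(2\pi)^{-n}$, put
$$A(\lambda,g)=-i\alpha\lambda^{n-2}E(\bar\lambda)^*\,(I+gVR_0(\lambda))^{-1}gV\,E(\lambda),\qquad f(\lambda,g,z)=\det\big(I+zA(\lambda,g)\big).$$
The function $f$ is holomorphic in all its variables. We use the following standard facts; see [DZ, Chapter 3 and Appendix C], [CH10, §2] and [Cu, §2].

**(F1)** With $T(\lambda)=i\alpha\lambda^{n-2}E(\lambda)E(\bar\lambda)^*$ one has $R_0(e^{im\pi}\lambda)=R_0(\lambda)-mT(\lambda)$. Hence
$$I+gVR_0(e^{im\pi}\lambda)=(I+gVR_0(\lambda))\big(I-m(I+gVR_0(\lambda))^{-1}gVT(\lambda)\big),$$
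and the last factor has determinant $f(\lambda,g,m)$. For fixed $g$, the large zeros $\lambda$ of $f(\cdot,g,m)$ in the upper half-plane correspond to resonances $e^{im\pi}\lambda$ of $gV$. For fixed $\lambda$, the zeros of $f(\lambda,\cdot,m)$ are the points $-1/\kappa$ of the disc $|g|\le c_0|\lambda|$, where $\kappa$ is an eigenvalue of $VR_0(e^{im\pi}\lambda)$. Both correspondences preserve algebraic multiplicity.

**(F2)** For real $g$ and $\lambda>0$, the operator $I+A(\lambda,g)$ is the scattering matrix, and is unitary.

**(F3)** On $\mathcal S$ one has $\|E(\lambda)\|_{HS}\le C$ and $\|E(\lambda)\|\le C|\lambda|^{-(n-1)/2}$. The latter is the trace estimate for real $\lambda$, extended to $\mathcal S$ by expanding $e^{-(\operatorname{Im}\lambda)x\cdot\omega}$. Hence
$$\|A(\lambda,g)\|\le C|g|/|\lambda|,\qquad\|A(\lambda,g)\|_1\le C|g||\lambda|^{n-2}\qquad(\lambda\in\mathcal S).\tag{2.1}$$
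In particular, for fixed $g,m$ and large $\lambda>0$,
$$f(\lambda,g,m)=e^{\psi(\lambda)},\qquad\psi=\operatorname{tr}\log(I+mA)=O(\lambda^{n-2}).\tag{2.2}$$

Let $\Pi_l$ project onto spherical harmonics of degree less than $l$. It has rank $O(l^{n-1})$. Taylor expansion of the exponential gives
$$\|E(\lambda)(I-\Pi_l)\|\le e^{C|\lambda|-l}.\tag{2.3}$$
Suppose that $Q=XE(\lambda)Y$ with $\|X\|\|Y\|\le e^{C|\lambda|}$, for example $Q=A(\lambda,g)$. Then its singular values satisfy
$$s_j(Q)\le\exp\big(C|\lambda|-cj^{1/(n-1)}\big).\tag{2.4}$$
By Weyl's inequality, its eigenvalues, ordered by decreasing modulus, obey a bound of the same form. Summing (2.4) gives
$$\log|\det(I+zQ)|\le C(|\lambda|+\log^+|z|)^n,\qquad\|Q\|_1\le C(1+\|Q\|)|\lambda|^{n-1}.\tag{2.5}$$

Let $J\varphi(\omega)=\varphi(-\omega)$. If $V$ is even, then $A$ commutes with $J$. In that case $f$ is the product of two *parity factors*, the determinants on even and on odd functions. Each satisfies (2.2) and (2.5).

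## 3. Lemmas on holomorphic functions

The first lemma turns one large value into many zeros.

**Lemma 3.1.** *For each $\varepsilon\in(0,\frac18)$ there is $\delta>0$ with the following property. Let $r,M>0$, and let $h$ be holomorphic near $\mathcal A=\{\varepsilon r\le|\lambda|\le r,\ \operatorname{Im}\lambda\ge0\}$. Suppose that:*

1. *$\log|h|\le M/\varepsilon$ on $\mathcal A$;*
2. *$h=e^\psi$ on $[\varepsilon r,r]$, with $\psi$ continuous and $|\psi|\le\delta M$;*
3. *$\log|h(\lambda_1)|\ge M$ for some $\lambda_1$ in the closed first quadrant with $2\varepsilon r\le|\lambda_1|\le r/2$.*

*Then $h$ has at least $\delta M$ zeros in the interior of $\mathcal A$.*

*Proof.* Rescale so that $r=1$, and suppose there are fewer than $\delta M$ interior zeros $a_j$. Put $b(\lambda)=\prod(\lambda-a_j)/(\lambda-\bar a_j)$. On the real line each factor has modulus one and a continuous argument bounded by $2\pi$. So $h/b=e^{M\phi}$, where $\phi$ is holomorphic inside $\mathcal A$, continuous up to $(\varepsilon,1)$, and satisfies $|\phi|\le8\delta$ on that interval.

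The function $(\operatorname{Re}\phi-\delta)^+$, extended by zero across $(\varepsilon,1)$, is subharmonic. Its area integral is at most $C/\varepsilon$, by hypothesis 1 and the local integrability of the logarithm. The submean inequality on discs of radius $\varepsilon/2$ gives $\operatorname{Re}\phi\le C_\varepsilon$, with $C_\varepsilon\ge1$, on
$$\Omega=\{3\varepsilon/2<|\lambda|<3/4,\ 0<\arg\lambda<3\pi/4\}.$$
Thus $\Phi=\phi/(2C_\varepsilon-\phi)$ satisfies $|\Phi|\le1$ in $\Omega$, and $|\Phi|\le8\delta$ on the real side of $\Omega$. By the two-constants theorem, $|\Phi(\lambda_1)|\le(8\delta)^\theta$ with $\theta=\theta(\varepsilon)>0$. For small $\delta$ this forces $|\phi(\lambda_1)|<1$. But $|b|\le1$ and hypothesis 3 give $\operatorname{Re}\phi(\lambda_1)\ge1$. ∎

**Lemma 3.2.** *Let $F$ be holomorphic on $|g|\le cr$, with $F(0)=1$ and $\log|F|\le Cr^n$. Let $P(g)=\prod(1-g/g_j)$, the product over the zeros of $F$ with $|g_j|<\sqrt r$. Then, for large $r$,*
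$$\deg P=O(r^n/\log r),\qquad\log|F(g)/P(g)|=O(|g|\,r^{n-1/2})\quad\text{for }|g|\le\sqrt r/2 .$$

*Proof.* The degree bound is Jensen's formula. On $|g|=2\sqrt r$ we have $|P|\ge1$, so $\log|F/P|\le Cr^n$ inside that circle. Apply the Borel–Carathéodory inequality to $\log(F/P)$ on $|g|<\sqrt r$. ∎

**Lemma 3.3.** *Let $M_\nu>0$, and let $P_\nu$ be polynomials of degree $d_\nu\le CM_\nu/\nu$. Suppose that $\log|P_\nu(g_\nu)|\ge M_\nu$ for some $|g_\nu|\le2$. Then every $g\in\mathbb C$ outside a set of Hausdorff dimension zero satisfies $\log|P_\nu(g)|\ge M_\nu/2$ for all large $\nu$.*

*Proof.* We first recall Cartan's lemma. If $q$ is monic of degree $d$ and $s,\eta>0$, then $\{|q|<\eta^d\}$ is covered by discs whose radii satisfy $\sum\rho^s\le C_s\eta^s$. Indeed, since $d!\ge(d/e)^d$, each point of this set is, for some $1\le k\le d$, the centre of a disc of radius $\eta(ek/d)^{1/s}$ containing at least $k$ zeros. Vitali's covering lemma then gives the bound.

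Fix an integer $\Gamma\ge2$. Let $q_\nu$ be the monic polynomial formed from the zeros of $P_\nu$ of modulus at most $2\Gamma$. Comparing linear factors gives
$$|P_\nu(g)|\ge(3\Gamma)^{-d_\nu}|q_\nu(g)|\,|P_\nu(g_\nu)|\qquad(|g|\le\Gamma).$$
Take $\eta=e^{-\sqrt\nu}$. Outside the Cartan discs of $q_\nu$ we obtain $\log|P_\nu(g)|\ge M_\nu-O(M_\nu/\sqrt\nu)$. Since $\sum e^{-s\sqrt\nu}<\infty$ for every $s>0$, the points lying in these discs for infinitely many $\nu$ form a set of dimension zero. Take the union over $\Gamma$. ∎

**Corollary 3.4.** *Fix $m$. Suppose that for all large $\sigma$ there is $|g_\sigma|\le2$ with $\log|f(i\sigma,g_\sigma,m)|\ge c_1\sigma^n$. Then, for $g$ outside a set of dimension zero, $N_m(r;gV)\ge cr^n$ for all large $r$, with $c=c(c_1,V)>0$. If $V$ is even, it suffices to assume the bound for one parity factor.*

*Proof.* Take $\sigma=2^\nu$. By (2.5), Lemma 3.2 applies to $f(i\sigma,\cdot,m)$ and yields polynomials of degree $O(\sigma^n/\nu)$. Lemma 3.3 gives $\log|f(i\sigma,g,m)|\ge c_1\sigma^n/3$ for non-exceptional $g$ and large $\nu$. Apply Lemma 3.1 with $r=2\sigma$, using (2.5) and (2.2) for its first two hypotheses. The conclusion follows from (F1) and the monotonicity of $N_m$. ∎

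**Lemma 3.5.** *Let $0<\varepsilon<\frac12$ and $M>0$. Let $h$ be holomorphic near the half-disc $D=\{|\lambda-r|\le(1-\varepsilon)r,\ \operatorname{Im}\lambda\ge0\}$. Suppose that $e^{-i\theta}h$ is real on the diameter, for a real $L$-Lipschitz function $\theta$. Suppose also that $\log|h|\le-M$ on $D\cap\{|\lambda|\le2\varepsilon r\}$. Then*
$$\max_D\log^+|h|\ge\varepsilon M/\pi+\log|h(r)|-CLr .$$

*Proof.* Extend $\theta-\theta(r)$ to an $L$-Lipschitz function supported in $[-r,3r]$. Its Schwarz integral $\eta$ is holomorphic in the upper half-plane, has this function as its boundary real part, and satisfies $|\eta|\le CLr$. The function $e^{-i\theta(r)-i\eta}h$ is real on the diameter, so it extends to the full disc by reflection. The submean inequality gives
$$\log|h(r)|\le\frac1\pi\int_0^\pi\log|h(r+(1-\varepsilon)re^{it})|\,dt+CLr .$$
The arc $\pi-\varepsilon\le t\le\pi$ lies in $|\lambda|\le2\varepsilon r$, and the claim follows. ∎

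## 4. Odd dimensions: proof of Theorem 1(b)

Let $n\ge3$ be odd. Then $K(\lambda)=VR_0(\lambda)$ is an entire family of compact operators. List its eigenvalues $\kappa_j(\lambda)$ by decreasing modulus, padding with zeros if necessary. Put
$$v_k(\lambda)=\sum_{j\le k}\log|\kappa_j(\lambda)|,\qquad U(\lambda)=\sum_j\log^+|\kappa_j(\lambda)|,\qquad M(R)=\max_{|\lambda|\le R}U(\lambda).$$
The function $v_k$ is the logarithm of the spectral radius of $\wedge^kK(\lambda)$, so it is subharmonic by Vesentini's theorem [Ve]. Hence so is $U=\max_{k\ge0}v_k$, which is locally a finite maximum.

For large $|\lambda|$ with $\operatorname{Im}\lambda\ge0$ we have $U(\lambda)=0$. By (F1) and Jensen's formula, $U(-\lambda)$ is the mean of $\log|f(\lambda,g,1)|$ over $|g|=1$. Therefore, for large $R$,
$$M(R)\le CR^n.\tag{4.1}$$

Fix $p\in(0,1)$ with $n/p<n+\frac12$. The next lemma shows that decay of $K$ in the physical half-plane forces growth of its eigenvalues elsewhere.

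**Lemma 4.1.** *There are $c,C_0>0$ with the following property. Let $k,s\ge1$ and $R\ge2s$. If*
$$X:=\max_{|\lambda|\le s}v_k(\lambda)+k(2\log s-C_0)>0,$$
*then $M(R)\ge c(R/s)^pX-2k\log s$.*

*Proof.* Choose $\beta\in(0,\pi/2)$ with $p(\pi/2+\beta)<\pi/2$, and let $\Sigma=\{\beta\le\arg\lambda\le\pi-\beta\}$. By the spectral theorem, $\|K(\lambda)\|\le e^{C_0}|\lambda|^{-2}$ on $\Sigma$. So $w=v_k+k(2\log s-C_0)$ is nonpositive on $is+\Sigma$.

On the complement of $is+\Sigma$, the function $h(\lambda)=\operatorname{Re}(s+i\lambda)^p$ is harmonic and at least $c|\lambda-is|^p$. The maximum principle on the part of this complement inside $|\lambda|<R$ gives
$$w(\lambda)\le CR^{-p}h(\lambda)\max_{|\zeta|\le R}w^+(\zeta).$$
For $|\lambda|\le s$ we have $h\le(2s)^p$. Hence $X\le C(s/R)^p\big(M(R)+2k\log s\big)$. ∎

**Step 1: a lower bound for $M$.** The nonzero eigenvalues of $K(0)$ are those of the self-adjoint operator $(-\Delta)^{-1/2}V(-\Delta)^{-1/2}$. By the Birman–Schwinger principle, the number with modulus greater than $1/t$ is the total number of negative eigenvalues of $-\Delta+tV$ and $-\Delta-tV$. By Weyl's law [RS, Theorem XIII.80], this is asymptotic to $c_nt^{n/2}\int|V|^{n/2}$, with $c_n>0$. Hence $|\kappa_k(0)|\ge ck^{-2/n}$.

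It follows that $X\ge k$ in Lemma 4.1 when $s=C_1k^{1/n}$ and $C_1$ is large. Take
$$k=\Big\lfloor\big(R/(C_2(\log R)^{1/p})\big)^n\Big\rfloor$$
with $C_2$ large. For large $R$ the lemma gives
$$M(R)\ge k\log R\ge R^n(\log R)^{1/2-n}.\tag{4.2}$$

**Step 2: counting eigenvalues.** Suppose that $K(\lambda)$ has $k$ eigenvalues of modulus at least $R^{-1/2}$, where $|\lambda|\le R$ and $R$ is large. With $s=R$ we then have $X\ge k\log R$. Fix $L\ge2$ with $cL^p\ge3$. Lemma 4.1 at radius $LR$ gives
$$k\le M(LR)/\log R.\tag{4.3}$$

**Step 3: choice of radii.** There is $C_*\ge1$ such that, for all large $t$, the interval $[t_0,t]$ with $t_0=t(\log t)^{-1/(4n)}$ contains a radius $R$ satisfying
$$M(2LR)\le C_*M(R).\tag{4.4}$$
Otherwise, iteration gives $M(t)/M(t_0)\ge C_*^{\lfloor\log\log t/(4n\log2L)\rfloor}$. But (4.1) and (4.2) bound this ratio by $C(\log t)^n$, which is a contradiction when $C_*$ is large.

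For $t=2^\nu$, choose such a radius $R_\nu$ and put $M_\nu=M(R_\nu)$. By (4.2),
$$M_\nu\ge t^n(\log t)^{1/4-n}.\tag{4.5}$$
Choose $\lambda_\nu$ with $|\lambda_\nu|=R_\nu$, $\operatorname{Im}\lambda_\nu>0$ and $U(-\lambda_\nu)=M_\nu$. The kernels of $K(\lambda)$ and $K(-\bar\lambda)$ are complex conjugates, so we may assume $\operatorname{Re}\lambda_\nu\ge0$.

**Step 4: counting resonances.** Put $r=2R_\nu$ and $\varepsilon=1/(9C_*)$. For $\lambda$ in the half-annulus $\mathcal A$ of Lemma 3.1, let $P_\lambda$ be the polynomial that Lemma 3.2 associates with $f(\lambda,\cdot,1)$. By (F1),
$$P_\lambda(g)=\prod_{|\kappa_j(-\lambda)|>r^{-1/2}}\big(1+g\kappa_j(-\lambda)\big).$$
By (4.3) and (4.4), $\deg P_\lambda=O(M_\nu/\nu)$. By (4.5), the error in Lemma 3.2 is $o(M_\nu)$ for fixed $g$. Thus, uniformly on $\mathcal A$,
$$\log|f(\lambda,g,1)|\le U(-\lambda)+\deg P_\lambda\cdot\log(1+|g|)+o(M_\nu)\le(C_*+o(1))M_\nu .$$

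The mean of $\log|P_{\lambda_\nu}|$ over the unit circle is $M_\nu$, so Lemma 3.3 applies. For $g$ outside a set of dimension zero and all large $\nu$, it gives $\log|f(\lambda_\nu,g,1)|\ge M_\nu/3$.

Lemma 3.1 with $M=M_\nu/3$, together with (2.2), now gives $N(2^{\nu+1};gV)\ge\delta M_\nu/3$. By (4.5) and monotonicity, $N(r;gV)\ge cr^n(\log r)^{1/4-n}$ for all large $r$. This proves Theorem 1(b). ∎

## 5. The second Born term: proof of Theorem 1(a) and (c)

For large $\sigma>0$, let $G=(-\Delta+\sigma^2)^{-1/2}$ on $L^2(\mathbb R^n)$, and let $E_\sigma=(\alpha\sigma^{n-2})^{1/2}E(i\sigma)$. We regard $E_\sigma\varphi$ as a function on $\mathbb R^n$ when needed. Fix a real $\chi\in C_c^\infty$ equal to $1$ on $B$, and put
$$W=GVE_\sigma,\qquad W_1=G^{-1}\chi E_\sigma,\qquad H=GVG .$$
Then $\|W\|+\|W_1\|\le e^{C\sigma}$. The operator $H$ is self-adjoint with $\|H\|=O(\sigma^{-2})$, and $W_1^*W=E_\sigma^*VE_\sigma$ is self-adjoint. Since $E(-i\sigma)=E(i\sigma)J$, the resolvent identity gives
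$$A(i\sigma,g)=i^{n+1}J\big(gW_1^*W-g^2W^*(I+gH)^{-1}W\big).\tag{5.1}$$

**Proposition 5.1.** *There is $c>0$ such that, for large $\sigma$, each of the self-adjoint operators $\pm WJW^*$ has at least $c\sigma^{n-1}$ eigenvalues larger than $e^{c\sigma}$.*

*Proof.* The kernel of $E_\sigma JE_\sigma^*$ depends only on $x-y$. So translating $V$ conjugates $WJW^*$ by a unitary operator. Multiplying $V$ by a nonzero real constant multiplies $WJW^*$ by a positive constant. We may therefore assume that $0$ is a Lebesgue point of $V$ and that $V(0)=1$.

*Step 1: testing $V$ against polynomials.* We use the Remez inequality of Brudnyi and Ganzburg [BG]. If a measurable subset of a ball has relative measure at least $1-\beta$, then the supremum over the ball of the modulus of a real polynomial of degree at most $d$ is at most
$$\mathsf T_d\Big(\frac{1+\beta^{1/n}}{1-\beta^{1/n}}\Big)$$
times its supremum over the subset. Here $\mathsf T_d$ is the Chebyshev polynomial.

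Applying this to $|q|^2$ gives $\beta=\beta(n)>0$ with the following property. If $q$ is a complex polynomial of degree at most $k$ with $\sup|q|=1$ on a ball, then $|q|\ge\tau:=e^{-k/1000}$ on a subset of relative measure at least $\beta$.

Fix $B_\delta=B(0,\delta)$ with $\int_{B_\delta}|V-1|\le\beta|B_\delta|/8$. Fix $\zeta\in C_c^\infty(B_\delta;[0,1])$ equal to $1$ outside a subset of $B_\delta$ of measure $\beta|B_\delta|/2$. For $q$ normalized on $B_\delta$ as above, put $\psi=\zeta\bar q/(|q|^2+\tau^2)$. Then
$$\int Vq\psi\ge\int\zeta\frac{|q|^2}{|q|^2+\tau^2}-\int_{B_\delta}|V-1|\ge\frac{\beta|B_\delta|}8 .\tag{5.2}$$
Moreover $|\psi|\le\tau^{-1}$, and Markov's inequality gives $|\nabla\psi|\le Ck^2\tau^{-2}$.

Let $u=E(i\sigma)\varphi$, and let $q$ be its Taylor polynomial of degree $k=\lceil10\delta\sigma\rceil$. On $B_\delta$,
$$|u-q|\le Ce^{e\delta\sigma-k}\|\varphi\|\le Ce^{-7\delta\sigma}\|\varphi\|.$$
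If $q\ne0$, apply (5.2) to $q/\sup_{B_\delta}|q|$. This gives
$$c\sup_{B_\delta}|q|\le\|GVu\|\,\|G^{-1}\psi\|+C\tau^{-1}e^{-7\delta\sigma}\|\varphi\|.$$
We have $\|G^{-1}\psi\|\le C\sigma^2\tau^{-2}$ and $\tau^{-2}\le Ce^{\delta\sigma/50}$. Hence, for large $\sigma$ and all $\varphi$,
$$\|E(i\sigma)\varphi\|_{L^2(B_\delta)}\le e^{\delta\sigma/10}\|W\varphi\|+\|\varphi\|.\tag{5.3}$$

*Step 2: low spherical harmonics.* For a spherical harmonic $Y$ of degree $l$,
$$E(i\sigma)Y(x)=(-1)^l(2\pi)^{n/2}s^{1-n/2}I_a(s)\,Y(x/|x|),\qquad s=\sigma|x|,\quad a=l+\tfrac n2-1 .$$
Keep only the term $j=\lfloor s/2\rfloor$ in the series $I_a(s)=\sum_j(s/2)^{2j+a}/(j!\,\Gamma(j+a+1))$. For large $s$ and $a+1\le s/2$, Stirling's formula gives $I_a(s)\ge cs^{-1}2^{-a}e^s$. Integrating over $\delta/2\le|x|\le\delta$, we find for large $\sigma$ that
$$\|E(i\sigma)Y\|_{L^2(B_\delta)}\ge e^{\delta\sigma/3}\|Y\|\qquad\text{when }l\le\delta\sigma/8 .$$

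Let $\Pi$ project onto these degrees. Harmonics of different degrees have orthogonal images in $L^2(B_\delta)$, so (5.3) yields
$$\|\Pi\varphi\|^2\le\eta^2\big(\|W\varphi\|^2+\|\varphi\|^2\big),\qquad\eta=e^{-\delta\sigma/5}.\tag{5.4}$$

*Step 3: min–max.* Let $v\in\operatorname{Ran}\Pi$ satisfy $Jv=\pm v$. For either sign, such $v$ form a space of dimension at least $c\sigma^{n-1}$. Put $\varphi=(I+W^*W)^{-1}v$ and $y=W\varphi$. Then $\|\varphi\|^2+\|y\|^2=\langle v,\Pi\varphi\rangle$, so (5.4) gives $\|\varphi\|^2+\|y\|^2\le\eta^2\|v\|^2$. Since $W^*y=v-\varphi$, the linear map $v\mapsto y$ is injective, and
$$\pm\langle WJW^*y,y\rangle\ge(1-2\eta-\eta^2)\|v\|^2\ge\tfrac12\eta^{-2}\|y\|^2 .$$
The min–max principle completes the proof. ∎

### Proof of Theorem 1(a)

Let $n$ be even and fix $m\ne0$. Write $mi^{n+1}=im'$, where $m'=\pm m$. For $t\in[1,2]$ put
$$X=t^2(I+itH)^{-1},\qquad Y=J-m'tW_1^*W+im'W^*XW .$$
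By (5.1), $f(i\sigma,it,m)=\det(JY)$. We compare this with the determinant in which the second Born term is frozen:
$$F(t)=\det\big(I-m'tJW_1^*W+im'JW^*W\big),\qquad t\in\mathbb C .$$

For large $\sigma$ we have $\|X\|\le4$ and $\operatorname{Re}X\ge\frac12$. Since $J-m'tW_1^*W$ is self-adjoint,
$$|\operatorname{Im}\langle Y\varphi,\varphi\rangle|\ge\tfrac12|m'|\,\|W\varphi\|^2.\tag{5.5}$$
If $Y\varphi=0$, then $W\varphi=0$, and hence $J\varphi=0$. Since $Y-J$ is compact, $Y$ is invertible.

Put $Q=m'WY^{-1}W^*$. Taking $\varphi=Y^{-1}W^*y$ in (5.5) gives $\|Q\|\le2$. The identity $Y^{-1}=J-J(Y-J)Y^{-1}$ gives
$$Q=m'WJ\big(W^*+(tW_1^*-iW^*X)Q\big).$$
So (2.5) applies to $Q$, and $\|Q\|_1=O(\sigma^{n-1})$. By multiplicativity and cyclicity of the determinant,
$$F(t)=f(i\sigma,it,m)\,\det\big(I+i(I-X)Q\big).$$
Therefore
$$\log|f(i\sigma,it,m)|\ge\log|F(t)|-O(\sigma^{n-1})\qquad(1\le t\le2).\tag{5.6}$$

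The function $F$ is entire, and $\log|F|\le C\sigma^n$ for $|t|\le\sigma$ by (2.5). Since $WJW^*$ is self-adjoint and $|m'|\ge1$, Proposition 5.1 gives
$$\log|F(0)|=\log|\det(I+im'WJW^*)|\ge c\sigma^n,$$
with $c$ independent of $m$.

Apply Lemma 3.2 to $F/F(0)$. By Chebyshev's extremal inequality, a polynomial of degree $d$ with $P(0)=1$ satisfies $\max_{[1,2]}|P|\ge1/\mathsf T_d(3)\ge6^{-d}$. Here $d=O(\sigma^n/\log\sigma)$, so
$$\max_{[1,2]}\log|F|\ge c\sigma^n-o(\sigma^n).$$
By (5.6), Corollary 3.4 applies, with a constant independent of $m$. The union over $m$ of the exceptional sets still has dimension zero. ∎

### Proof of Theorem 1(c)

Let $n$ be odd, and put $J'=i^{n+1}J=\pm J$. We verify the hypothesis of Corollary 3.4 with $g_\sigma=i$.

*Suppose $V$ is even.* Let $P=(I+J')/2$, and let $A_+$ be the restriction of $A(i\sigma,i)$ to $\operatorname{Ran}P$. By (5.1), $\operatorname{Re}A_+\ge\frac12PW^*WP$. Factoring $(I+\operatorname{Re}A_+)^{1/2}$ out of both sides of $I+A_+$ leaves $I$ plus a skew-adjoint operator. Hence
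$$|\det(I+A_+)|\ge\det(I+\operatorname{Re}A_+)\ge\det\big(I+\tfrac12WPW^*\big)\ge e^{c\sigma^n}.$$
The last step uses $WPW^*\ge WJ'W^*$ and Proposition 5.1.

*Suppose $V$ has one sign.* Replacing $(g,V)$ by $(-g,-V)$, we may assume $V\ge0$. Put
$$\Theta=V^{1/2}E_\sigma J'E_\sigma^*V^{1/2},\qquad X=i(I+iV^{1/2}G^2V^{1/2})^{-1}=i+O(\sigma^{-2}).$$
Then $\Theta$ is self-adjoint, and
$$f(i\sigma,i,1)=\det(I+X\Theta)=\det\big(I+(X-i)\Theta(I+i\Theta)^{-1}\big)\det(I+i\Theta).$$
The operator $\Theta(I+i\Theta)^{-1}$ has norm at most $1$, and so has trace norm $O(\sigma^{n-1})$ by (2.5). The first determinant on the right is therefore $\exp O(\sigma^{n-3})$.

For the second, note that $WJ'W^*=(GV^{1/2})\Theta(GV^{1/2})^*$ and $\|GV^{1/2}\|\le1$. So the singular values of $\Theta$ dominate those of $WJW^*$, and Proposition 5.1 gives $|\det(I+i\Theta)|\ge e^{c\sigma^n}$. ∎

## 6. No exceptional couplings: proof of Theorems 2 and 3

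Set $g=1$ and omit it from the notation. Let $\mu_j(\lambda)$ be the eigenvalues of $A(\lambda)$, ordered by decreasing modulus.

**Lemma 6.1.** *For all large real $r$, at least $cr^{n-1}$ of the numbers $|\mu_j(r)|$ are at least $c/r$.*

*Proof.* The first Born term $A_1=-i\alpha r^{n-2}E(r)^*VE(r)$ has kernel $-i\alpha r^{n-2}\hat V(r(\omega-\omega'))$. Rescaling near the diagonal and applying Fatou's lemma gives
$$\liminf_{r\to\infty}r^{3-n}\|A_1\|_{HS}^2\ge\alpha^2\int_{\mathbb S^{n-1}}\int_{\omega^\perp}|\hat V(\xi)|^2\,d\xi\,d\omega>0 .$$
By (F3), $\|A-A_1\|_{HS}=O(r^{(n-5)/2})$. By (F2), $A(r)$ is normal, so $\sum|\mu_j|^2\ge cr^{n-3}$.

By (2.1), the eigenvalues of modulus below $c'/r$ contribute at most $Cc'r^{n-3}$ to this sum. Each of the others contributes at most $C/r^2$. Take $c'$ small. ∎

### Proof of Theorem 2(a)

If $V$ is radial, $A(\lambda)$ acts on spherical harmonics of degree $l$ as a scalar $a_l(\lambda)$. By (2.3), $|a_l(\lambda)|\le e^{C|\lambda|-l}$.

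Call $l$ *good* if $l\ge c_1r$ and $|a_l(r)|\ge c/r$. By Lemma 6.1, for small $c_1$ the good degrees have total multiplicity at least $cr^{n-1}/2$. Fix $\varepsilon$ so small that, for all good $l$, we have $\log|a_l|\le-c_1r/2$ when $\varepsilon r\le|\lambda|\le2\varepsilon r$.

Put $\theta_l=\frac1{2i}\log(1+a_l)$. For large $\lambda$ it is holomorphic and $O(1/|\lambda|)$ on $\mathcal S$, and it is real on the real axis. By Cauchy's estimate, its Lipschitz constant on $[\varepsilon r,2r]$ is $O(1/r)$. Moreover $e^{-i\theta_l}a_l/i=2\sin\theta_l$ is real there. Lemma 3.5 gives a point $\lambda_1$ of the first quadrant with
$$\varepsilon r\le|\lambda_1|\le2r,\qquad\log|a_l(\lambda_1)|\ge c_2r ,$$
where $c_2$ is independent of the good degree $l$.

Apply Lemma 3.1 to $1+ma_l$, with outer radius $4r$ and $M=c_2r/2$. For $r\ge r_0(V,m)$, this function has at least $c_3r$ zeros in the upper half of $|\lambda|\le4r$. It occurs as a factor of $f(\lambda,m)$ with the multiplicity of the degree $l$. Summing over good $l$ gives $N_m(4r;V)\ge cr^n$. ∎

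### Large eigenvalues of the scattering matrix

For general $V$, we apply the same argument to a Taylor coefficient of the determinant.

**Proposition 6.2.** *For every $V$ there are $c,\varepsilon>0$ such that, for all large $r$, some $\lambda_1$ in the closed first quadrant satisfies*
$$\varepsilon r\le|\lambda_1|\le2r,\qquad\sum_j\log(1+|\mu_j(\lambda_1)|)\ge cr^n .$$

*Proof.* Expand $f\big(\lambda,\frac{1+w}2\big)=\sum_kb_k(\lambda)(iw)^k$. For large real $\lambda$, write $\mu_j=e^{2i\theta_j}-1$ with $\theta_j$ real and small. Then
$$f\Big(\lambda,\frac{1+w}2\Big)=e^{i\theta}\prod_j(\cos\theta_j+iw\sin\theta_j),\qquad\theta=\sum_j\theta_j=\frac1{2i}\operatorname{tr}\log(I+A).\tag{6.1}$$
Thus $e^{-i\theta}b_k$ is real for real $\lambda$. By (2.1) and Cauchy's estimate, $|\theta'(\lambda)|\le C\lambda^{n-2}$. Also $|b_k(r)|\le(\sum_j|\sin\theta_j|)^k\le(Cr^{n-2})^k$.

Take $\lambda=r$ and $w=r^2$ in (6.1). Every factor has modulus at least $1$. By Lemma 6.1, the product has modulus at least $\exp(cr^{n-1}\log r)$. If $c_1$ is small, the terms of the series with $k\le c_1r^{n-1}$ account for at most half of this. So some $k>c_1r^{n-1}$ satisfies $|b_k(r)|r^{2k}\ge2^{-k}$, and therefore
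$$\log|b_k(r)|\ge-3k\log r.\tag{6.2}$$

Cauchy's estimate on $|w|=e^s$, together with (2.5), gives
$$\log|b_k(\lambda)|\le C(|\lambda|+s)^n-ks\qquad(s\ge0).$$
Taking $\lambda=s=r$ and comparing with (6.2), we find $k\le Cr^{n-1}$. Taking $s=\varepsilon r$ and $\varepsilon r\le|\lambda|\le2\varepsilon r$, we find for small $\varepsilon$ that
$$\log|b_k(\lambda)|\le C(3\varepsilon r)^n-c_1\varepsilon r^n\le-\tfrac12c_1\varepsilon r^n .$$

Lemma 3.5 now gives $\lambda_1$ with $\log|b_k(\lambda_1)|\ge cr^n$. Finally, Cauchy's estimate on $|w|=1$ gives $|b_k(\lambda_1)|\le\prod_j(1+|\mu_j(\lambda_1)|)$. ∎

By the eigenvalue version of (2.4), we can fix an integer $j_0\le Cr^{n-1}$ such that
$$\sum_{j>j_0}|\mu_j(\lambda)|\le e^{-2r}\tag{6.3}$$
for all $|\lambda|\le4r$ in the domain of $A$.

### Proof of Theorem 3

Take $\lambda_1$ from Proposition 6.2, and write $\mu_j=\mu_j(\lambda_1)$. Discard the integers at distance less than $\frac12$ from some $-1/\mu_j$ with $j\le j_0$. There are at most $j_0$ of them. For any other integer $m\ne0$,
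$$|1+m\mu_j|\ge\frac{1+|\mu_j|}{6|m|}\qquad(j\le j_0).$$
Indeed, the left side is at least $\frac12$ when $|\mu_j|\le1/(2|m|)$, and at least $|\mu_j|/2$ otherwise.

Let $|m|\le e^{c_3r}$, with $c_3\le1$ small. Proposition 6.2 and (6.3) give
$$\log|f(\lambda_1,m)|\ge cr^n-j_0\log(6|m|)-1\ge cr^n/2 .$$
By (2.5), $\log|f(\lambda,m)|\le Cr^n$ for $|\lambda|\le4r$, uniformly in these $m$.

For large real $\lambda\le4r$, the eigenvalues of $I+mA(\lambda)$ are
$$e^{i\theta_j}\big(\cos\theta_j+i(2m-1)\sin\theta_j\big).$$
They avoid $(-\infty,0]$ and have modulus between $1$ and $3|m|$. So $\psi=\operatorname{tr}\log(I+mA)$, defined with the principal logarithm, is a continuous logarithm of $f(\cdot,m)$. By (6.3), for large $r$,
$$|\psi|\le Cj_0(1+\log|m|)+1\le Cc_3r^n .$$

For small $c_3$, Lemma 3.1 therefore applies with outer radius $4r$ and $M=cr^n/2$. It gives $N_m(4r;V)\ge c'r^n$, which is the first assertion after rescaling $r$.

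For the second assertion, sum over the undiscarded $m$ with $1\le m\le a/\pi-1$. When $Cr^{n-1}\le a\le e^{cr}$ and $C$ is large, there are at least $a/(2\pi)$ of them. The upper bound is (1.1). ∎

### Proof of Theorem 2(b)

Take $\lambda_1$ from Proposition 6.2. Let $k$ be the number of $j$ with $|\mu_j(\lambda_1)|>1$, so that $k\le j_0$. The function $u(\lambda)=\log\|\wedge^kA(\lambda)\|$ is subharmonic. By Weyl's inequality and (6.3),
$$u(\lambda_1)\ge cr^n-j_0\log2-1\ge cr^n/2 .$$
Also $u\le Ck|\lambda|\le Cr^{n-1}|\lambda|$, and $u\le0$ for large real $\lambda$.

Consider the quarter annulus $r/L<|\lambda|<Lr$, $0<\arg\lambda<\pi/2$, with $L$ a large constant. On the inner arc, $u\le Cr^n/L$. On the outer arc, $u\le CLr^n$, and this arc has harmonic measure $O(L^{-2})$ from $\lambda_1$. So the two arcs contribute only $O(r^n/L)$ to the harmonic majorant of $u$ at $\lambda_1$. For large $L$ there must therefore be $\sigma\in[r/L,Lr]$ with $u(i\sigma)\ge cr^n/4$.

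Since $V$ is even, $J$ commutes with the self-adjoint operator in parentheses in (5.1). Since $n$ is even, it follows that $A(i\sigma)$ is skew-adjoint. Hence
$$|f(i\sigma,m)|=\prod_j\big(1+m^2s_j(A(i\sigma))^2\big)^{1/2}\ge e^{u(i\sigma)} .$$
Lemma 3.1 with outer radius $2\sigma$, together with (2.2) and (2.5), gives $N_m(2Lr;V)\ge c'r^n$ for all large $r$. ∎
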